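# Weyl sums of degree at least three are Gaussian at almost all scales

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed degree $d\ge3$, we prove that Weyl sums with random coefficients converge to complex Brownian motion along a set of lengths of logarithmic density one. The same holds for every skew translation of $\mathbb T^d$ with $d\ge4$. Both results follow from a rigidity theorem for random distributions invariant under affine maps and cubic phases.

## 1. Introduction

Write $e(x)=e^{2\pi ix}$ and
$$S_N(\alpha)=\sum_{n=1}^N e(\alpha_1n+\dots+\alpha_dn^d),\qquad \alpha\in\mathbb T^d .$$

**Previous results.** For $d=2$, the distribution of $S_N/\sqrt N$ is governed by theta functions. Limit laws are due to Jurkat–van Horne [JH] and Marklof [M], and an invariance principle to Cellarosi–Marklof [CM]. The limits are not Gaussian. Griffin and Marklof [GM] treated a fixed skew translation of $\mathbb T^2$, where typically there is convergence only along subsequences.

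No comparable renormalization is known for $d\ge3$. The problem of an invariance principle in these degrees is raised in [CM].

- The even moments of $|S_N|/\sqrt N$ up to order $2d+2$ are asymptotically Gaussian [VW].
- The moments up to order $d(d+1)$ are $N^{o(1)}$ [W, BDG]. Higher moments diverge, so the method of moments does not apply.
- Flaminio and Forni [FF] obtained upper bounds by dynamical methods.
- Chen, Kerr, Maynard and Shparlinski [CKMS] proved that, for almost every $\alpha$, one has $c\le|S_N|/\sqrt N\le C$ infinitely often.

To my knowledge, no limit law had been identified for any $d\ge3$, even along a subsequence.

**New results.** Given a sequence $(z_n)$, let $\mathcal W_N$ be the polygonal path on $[0,1]$ with $\mathcal W_N(k/N)=N^{-1/2}\sum_{n\le k}z_n$. Let $\mathcal W$ be complex Brownian motion with $\mathbb E|\mathcal W(1)|^2=1$.

**Theorem 1.** *Let $d\ge3$ and $z_n=e(\alpha_1n+\dots+\alpha_dn^d)$. There is a set $\mathcal N\subset\mathbb N$ of logarithmic density one such that $\mathcal W_N\Rightarrow\mathcal W$ along $\mathcal N$, for every absolutely continuous law of $\alpha$. In particular, along $\mathcal N$,*
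$$\operatorname{Leb}\{|S_N|>r\sqrt N\}\to e^{-r^2},\qquad \int_{\mathbb T^d}|S_N|\sim\tfrac12\sqrt{\pi N}.$$
*Moreover, $(S_N(\alpha)/\sqrt N)_{N\ge1}$ is dense in $\mathbb C$ for almost every $\alpha$.*

**Theorem 2.** *Let $d\ge4$, let $\alpha$ be any real number, and put*
$$\Lambda_\alpha(x_1,\dots,x_d)=(x_1+\alpha,\;x_2+x_1,\;\dots,\;x_d+x_{d-1}).$$
*Let $k\in\mathbb Z^d$ with $k_d\ne0$, and let $z_n=e(k\cdot\Lambda_\alpha^nx)$ with $x$ uniform in $\mathbb T^d$. Then $\mathcal W_N\Rightarrow\mathcal W$ along a set of logarithmic density one.*

The quadratic case shows that both ranges of $d$ are sharp (for Theorem 2, take $d=3$ and $\alpha=0$). I obtain no rate of convergence, and I do not remove the exceptional set of $N$.

Let $A$ be the additive group of real polynomials of degree at most 3, acting on $L^2(\mathbb R)$ by $f\mapsto e(Q)f$. Let $G$ be the solvable group generated by $A$, translations and unitary dilations.

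**Theorem 3.** *Let $\Theta$ be a random complex distribution on $\mathbb R$ with $G$-invariant law. Suppose that $\mathbb E|\Theta(f)|^2=\|f\|_2^2$ and $\mathbb E|\Theta(f)|^4\le2\|f\|_2^4$. Then $\Theta$ is complex Gaussian white noise.*

**Outline.** From a counterexample we extract a field whose self-joinings near the diagonal are described by a Lie group (§§4–6). Two nearby samples then differ by a deformation that is polynomial in the frequency variable (§7). Cubic invariance forces the information in a phase-space box to grow at least twice as fast with log-width as with log-height (§8). Dilation invariance makes the two rates equal, which is a contradiction (§9).

The proof borrows ideas from several sources: Lindeberg's replacement method, the joining theory of Veech and del Junco–Rudolph, Austin's sated extensions, Katok–Thouvenot slow entropy, the entropy comparisons of [LY, MT], and the semicontinuity of dimension in [HS].

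## 2. Deduction of Theorems 1 and 2

Let $(z_n)_{n\in\mathbb Z}$ be stationary with $|z_n|=1$. Suppose its law is unchanged by $z_n\mapsto e(Q(n))z_n$ for every $Q\in A$.

This holds for $e(\alpha_0+\dots+\alpha_dn^d)$ with uniform coefficients. It also holds in Theorem 2. There $k\cdot\Lambda_\alpha^nx=\sum_j\binom nj\theta_j$, and for $j<d$ the coefficient $\theta_j$ is $k_dx_{d-j}$ plus terms in earlier coordinates and $\alpha$. So $(\theta_0,\dots,\theta_{d-1})$ is uniform.

For real $N\ge1$ put $\Theta_N(f)=N^{-1/2}\sum z_nf(n/N)$. Its law is $A$-invariant. The $z_n$ are orthonormal, and $\mathbb E z_az_b\bar z_c\bar z_{c'}=0$ unless $\{a,b\}=\{c,c'\}$. Hence these laws are tight in $H^{-1}_{\rm loc}(\mathbb R)$, and their limits satisfy the moment conditions of Theorem 3.

Choose $\log N$ uniformly in $[0,U]$ and let $U\to\infty$. Every limit of the averaged law is $G$-invariant, so it is white noise. White noise is ergodic under the modulations $f\mapsto e(\xi x)f$, so it is extreme among $A$-invariant laws. Therefore the law of $\Theta_N$ converges to white noise in probability over $N$, and hence along a set $\mathcal N$ of logarithmic density one. Approximating indicators in $L^2$ gives the finite-dimensional distributions of $\mathcal W_N$, and the fourth moment bound gives tightness. This proves Theorem 2.

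Now weight $(\alpha_0,\dots,\alpha_d)$ by a continuous density. Any limit law of $\Theta_N$ along $\mathcal N$ is dominated by a multiple of white noise. It is invariant under modulations, since these shift $\alpha_1$ by $O(1/N)$. So it is white noise. Thus the path is asymptotically independent of the coefficients. We may therefore multiply it by $e(-\alpha_0)$ and use any integrable density.

Finally, if $S_N/\sqrt N$ avoided some disc for all $N$ on a set of positive measure, the uniform law on that set would give a contradiction. This proves Theorem 1. ∎

## 3. Fields and spreads

Let $\Gamma$ be $A$ or $G$. A *$\Gamma$-system* is a standard probability space with a measure-preserving right action of $\Gamma$. A *scalar field* on it is a bounded linear map $X:L^2(\mathbb R)\to L^4$ with $X(f)(\omega g)=X(gf)(\omega)$. A *field* is a finite tuple of scalar fields, and we write $X(f)=\sum_l X_l(f_l)$. The restriction $X1_S$ is $f\mapsto X(f1_S)$.

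By modulation invariance, scalar fields have a bounded covariance density:
$$\mathbb E\,X(f)\overline{Y(f')}=\int f\bar f'\,[X,Y]\,dx .$$
For tuples it is a matrix, and for $\Gamma=G$ it is constant. Put $[X]=[X,X]$.

For a positive semidefinite matrix function $\rho$, let $|\rho|$ be its trace and let $\rho(f)=\int f^{\mathsf T}\rho\bar f$. Its *mass* is $\int_0^1|\rho|$. Let $\|X\|^2$ be the mass of $[X]$, and put $\hat X(f)=\mathbb E\exp(i\operatorname{Re}X(f))$. The Gaussian field $W_\rho$ has $\hat W_\rho(f)=e^{-\rho(f)/4}$.

Countably many fields have a joint law on $(H^{-1}_{\rm loc})^{\mathbb N}$. We often glue two joinings along a common marginal. If both are ergodic, passing to an ergodic component makes the result ergodic.

**Lemma 1.** *Let $\mathcal I$ be the σ-algebra of $A$-invariant sets, and let $U=X(f)$. Then $\mathbb E(|U|^4\mid\mathcal I)=2\,\mathbb E(|U|^2\mid\mathcal I)^2$.*

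*Proof.* Since we may restrict to invariant sets, it suffices to compare expectations. Take $f$ bounded with compact support. After an arbitrarily small change in $L^2$, it is supported on finitely many disjoint compact intervals $I$ of length at most $\varepsilon$.

The spectrum of $U_I=X(f1_I)$ in $\hat A=\mathbb R^4$ lies in $C_I=\{(1,x,x^2,x^3):x\in I\}$. The spectrum of a product lies in the sum of the spectra. An unordered pair is determined by its first two power sums, so the products $U_IU_J$ are orthogonal for distinct unordered pairs. Hence
$$\mathbb E|U|^4=2\sum_{I\ne J}\mathbb E|U_I|^2|U_J|^2+O(\varepsilon).\tag{1}$$
For $I\ne J$, the sets $C_I-C_I$ and $C_J-C_J$ meet only at $0$. So each factor in (1) can be replaced by its conditional expectation on $\mathcal I$. Let $\varepsilon\to0$. ∎

Call a joint law *pure* if its covariances conditional on $\mathcal I$ are deterministic. Almost every ergodic component then has the same covariances. By Lemma 1, purity is equivalent to
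$$\mathbb E|U|^4\le2(\mathbb E|U|^2)^2\quad\text{for all }U=X(f).\tag{2}$$
By polarization, a pure law has the Gaussian values of $\mathbb E\,U_1U_2\bar U_3\bar U_4$.

**Lemma 2.** *Laws with uniformly bounded covariances are tight. If they are pure, then along a weakly convergent sequence the covariances converge weak-\* and the limit is pure. The same holds for mixtures of such pure laws whose covariances converge in probability to a single limit.*

*Proof.* The laws have bounded second moments in $H^{-3/4}_{\rm loc}$. Inequality (2) gives uniform integrability of squares, and it passes to the limit. ∎

**Lemma 3.** *Let $\mu$ be an ergodic $G$-invariant law of countably many fields.*

*(a) Dilations act ergodically, and $\mu$ is pure.*

*(b) Almost every $A$-ergodic component $\nu$ of $\mu$ has the following property. Take any ergodic joining of finitely many copies of $\nu$. For almost every $x$, the values of its covariance densities at $x$ are the covariances of an ergodic $G$-joining of copies of $\mu$.*

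*Proof.* (a) By Mautner's lemma, a dilation-invariant function is invariant under translations and the nonconstant monomial phases. Together with dilations, these generate $G$.

For a scalar field, $m(I)=\mathbb E(|X(1_I)|^2\mid\mathcal I)$ defines a stationary random measure. So $m([0,r])/r$ converges almost surely as $r\to0$. This is an ergodic stationary process in $\log r$, so it is a deterministic constant. Polarization gives purity.

(b) By Birkhoff's theorem and Fubini, for almost every $\nu$ and $x$ the logarithmic averages of the magnifications of $\nu$ about $x$ converge to $\mu$. Take such an $x$ that is also a Lebesgue point of the covariance densities, and apply the same averages to the joining. By Lemma 2, any limit is a pure joining of copies of $\mu$ with the required constant covariances. Average it over Følner sets of $G$, apply Lemma 2 again, and take an ergodic component. ∎

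Let $X$ be a field with ergodic law, supported in $[0,1]$ if $\Gamma=A$. A *copy* of $X$ is a field with the same law.

**Definition.** A matrix function $\rho$ is a *spread* of $X$ if, for every $M$, some ergodic $\Gamma$-system carries copies $X_1,\dots,X_M$ with $[X_i-X_j]=2\rho$ for all $i\ne j$. The field $X$ is *isolated* if it has no nonzero spread of sufficiently small mass.

**Lemma 4.** *The spreads form a weak-\* compact set. If a weak-\* closed set contains all $\frac12[X_i-X_j]$, $i\ne j$, for arbitrarily large ergodic families of copies, then it contains a spread.*

*Proof.* The densities lie in a compact metrizable set. By Ramsey's theorem, there are arbitrarily large subfamilies whose pair densities are arbitrarily close to one point. Restrict to $M$ members, pass to a limit by Lemma 2, and take an ergodic component. The same limit argument gives compactness. ∎

**Lemma 5.** *Let $X_1,\dots,X_M$ be as in the definition of a spread. Put $\bar X=\frac1M\sum X_i$ and $v_i=X_i-\bar X$. Then $[\bar X]=[X]-(1-\frac1M)\rho$, and*
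$$\Big\|\frac1M\sum_ie^{i\operatorname{Re}v_i(f)}-e^{-\rho(f)/4}\Big\|_1\le C\big(\rho(f)^{3/2}+M^{-1/2}\rho(f)\big).$$
*In particular, $\hat X(f)$ differs from $\hat{\bar X}(f)e^{-\rho(f)/4}$ by at most the same bound.*

*Proof.* The Gram matrix $\mathsf G$ of the $v_i(f)$ has real part $\rho(f)(\delta_{ij}-1/M)$. This gives the first claim. It also gives $\mathsf G\le\mathsf G+\bar{\mathsf G}\le2\rho(f)$, so $\sum|\mathsf G_{ij}|^2\le4M\rho(f)^2$.

By purity, $\frac1M\sum|v_i(f)|^2-\rho(f)$ and $\frac1M\sum v_i(f)^2$ therefore have $L^2$ norm $O(M^{-1/2}\rho(f))$. Expand the exponentials to second order and use $\sum v_i=0$. ∎

## 4. A Lie group of symmetries

From now on, suppose that Theorem 3 is false.

**Lemma 6.** *There is a nonzero isolated scalar $G$-field.*

*Proof.* The counterexample is pure, so it has a non-Gaussian ergodic component of variance 1. Hence for some $f$ and small $\lambda>0$, the quantity
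$$\big|\hat X(f)\,e^{\|X\|^2\|f\|_2^2/4}-1\big|-\lambda\|X\|^2$$
has positive supremum over ergodic scalar $G$-fields with $\|X\|\le1$. By Lemma 2 and convexity, the supremum is attained.

Suppose the maximizer has a small spread $\rho>0$. Replace it by $\bar X$ from Lemma 5, with $M$ large. The quantity increases by at least $\lambda\rho/2-O(\rho^{3/2}+M^{-1/2}\rho)>0$, a contradiction. ∎

In a self-joining, $Y$ and $Y'$ denote the two copies of a field $Y$.

**Lemma 7.** *Let $X$ be an isolated field on an ergodic $\Gamma$-system. There are $\eta>0$, an ergodic extension, a separable Hilbert space $K_1$ of scalar fields on it containing the components of $X$, and a group $\mathcal C$ of unitary operators on $K_1$ with these properties.*

1. *$\mathcal C$ preserves covariance densities.*
2. *The set $\mathcal U=\{c\in\mathcal C:\|cX-X\|\le\eta\}$ is strongly compact.*
3. *In every ergodic self-joining of the extension with $\|X-X'\|\le\eta$, there is $c\in\mathcal U$ with $Y'=cY$ for all $Y\in K_1$.*

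For $\Gamma=A$, the space $K_1$ is understood as a completion in $\|\cdot\|$. We only use its elements that come from copies of $X$.

*Proof.* Choose $\eta$ so that no spread has mass in $(0,8\eta^2]$. Let $Y$ be a copy of $X$. By Lemma 4, a $1/j$-separated set of copies within $2\eta$ of $Y$ has bounded size, uniformly over ergodic extensions.

Maximize this size successively for $j=1,2,\dots$ and take the inverse limit. In any further ergodic extension, a copy within $2\eta$ of $Y$ is within $1/j$ of an existing copy for every $j$. So it already exists.

Repeat this countably many times, so that a dense set of the copies at each stage is eventually treated. In the final inverse limit, let $\mathcal M$ consist of the copies reachable from $X$ by finite chains with steps of length at most $\eta$. In any ergodic extension, a copy within $\eta$ of an element of $\mathcal M$ belongs to $\mathcal M$. The copies reachable in $r$ steps form a compact set.

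Let $K_1$ be the closed span of the components of $\mathcal M$. Let $\mathcal C$ consist of the unitaries preserving $\mathcal M$ and covariance densities. Elements of $\mathcal U$ and their inverses increase chain distance from $X$ by at most one. So $\mathcal U$ is compact by Arzelà–Ascoli.

In a joining as in (3), induction along chains gives $\mathcal M'\subset\mathcal M$, and symmetry gives equality. Thus $Y\mapsto Y'$ defines the required $c$. ∎

We use the Gleason–Yamabe theorem [T]. It states that, given a neighbourhood of the identity in a locally compact group, some open subgroup has a compact normal subgroup inside that neighbourhood with Lie quotient.

**Proposition 8.** *There is an ergodic $G$-system $(\Omega,\mu)$ generated by a separable Hilbert space $K$ of scalar fields. There are a Lie group $\mathcal L$ acting faithfully and unitarily on $K$, a nonzero tuple $Z$ of smooth vectors, and $\eta_0>0$, with these properties.*

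1. *The map $\zeta\mapsto e^\zeta Z$ is bi-Lipschitz near $0$ in the Lie algebra $\mathfrak l$.*
2. *In every ergodic self-joining with $\|Z-Z'\|^2\le\eta_0$, we have $Y'=e^\zeta Y$ for all $Y\in K$, where $|\zeta|\le C\|Z-Z'\|$.*

*Proof.* Apply Lemma 7 to the field of Lemma 6, with $\eta<\|X\|$. Choose an open subgroup $\mathcal C'$ and a compact normal subgroup $\mathcal C_0\subset\mathcal C'$ with Lie quotient, such that $\mathcal C_0$ moves $X$ by at most $\eta/8$.

Let $K$ be the space of $\mathcal C_0$-fixed vectors. It has a dense sequence of smooth vectors $Z_1,Z_2,\dots$ with $\|Z_1-X\|\le\eta/4$. Let $\mathcal C_1$ be the pointwise stabilizer of $K$ in $\mathcal C$, and put $\mathcal L=\mathcal C'\mathcal C_1/\mathcal C_1$.

The stabilizers of $(Z_1,\dots,Z_m)$ are compact and decrease to $\mathcal C_1$. So they eventually lie in the open subgroup $\mathcal C'\mathcal C_1$. By the descending chain condition for compact Lie groups, they eventually equal $\mathcal C_1$. Take $Z=(Z_1,\dots,Z_m)$ for such an $m$. Its orbit map is an injective immersion, which gives (1).

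If $\|Z-Z'\|\le\eta/2$, Lemma 7 supplies $c\in\mathcal U$. By compactness, $c$ is close to $\mathcal C_1$ when $\|Z-Z'\|$ is small. This gives (2). Finally, pass to the factor generated by $K$; its ergodic self-joinings lift. ∎

As coordinates on $\Omega$ we use an orthonormal basis of $K$ whose linear span contains the components of $Z$.

Until §9, fix an $A$-ergodic component $\nu$ as in Lemma 3. For an ergodic self-joining of $\nu$, define a contraction $T(x)$ of $K$ by $\langle T(x)Y,Y_1\rangle=[Y',Y_1](x)$, and put $\sigma=|[Z-Z']|$. Lemma 3 and Proposition 8 give, for almost every $x$,
$$\sigma(x)\le\eta_0\ \Longrightarrow\ T(x)=e^{\zeta(x)},\quad|\zeta(x)|^2\asymp\sigma(x).\tag{3}$$
A compact set cannot contain arbitrarily many points at a fixed positive mutual distance. Hence:
$$\text{every spread }\rho\text{ of }Z1_S\text{ satisfies }\rho(x)=0\text{ or }|\rho(x)|\ge\eta_0/2\quad\text{a.e.}\tag{4}$$

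When joinings are glued, positivity of the Gram matrix gives $T_{13}(x)=T_{12}(x)T_{23}(x)$ wherever both factors are unitary.

## 5. High-frequency limits

In this section $\nu$ may be any ergodic $A$-invariant law of fields. Fix a countable set of test functions, dense among those supported in each rational interval. Call a compact set $\Omega_0$ *uniform* if the following hold for every coordinate $X$ and every such $f$.

- $\sup_{R\ge1}R^{-1}\int_{-R}^R|X(fe(\xi x))|^2d\xi$ is bounded on $\Omega_0$.
- For each rational box $J\subset A$, the averages of $F(\omega Q)$ over $Q\in nJ$ converge uniformly on $\Omega_0$ to $\nu(F)$. Here $F$ is $|X(f)|^2$, or belongs to a fixed countable convergence-determining family.

By the ergodic theorems and Egorov's theorem, uniform sets have measure arbitrarily close to one. For $g\in C_c^\infty$, put $g_{x,n}(y)=n^{1/2}g(n(y-x))$.

**Lemma 9.** *Let $\omega_n^1,\dots,\omega_n^M\in\Omega_0$ with $n\to\infty$. Along a subsequence there are bounded functions $[X,Y](x,\xi)$, indexed by the coordinates $X,Y$ of these points, with the following properties.*

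*(a) For $k\in C_c$ and $g\in C_c^\infty$,*
$$\int k(x)X(g_{x,n})\overline{Y(g_{x,n})}\,dx\to\iint k(x)|\hat g(\xi)|^2[X,Y](x,\xi)\,dx\,d\xi .$$

*(b) Moving all the points by $nq$, where $q\in A$, replaces $\xi$ by $\xi+q'(x)$. Replacing $n$ by $\lambda n$ replaces $\xi$ by $\lambda\xi$.*

*(c) For almost every quadratic polynomial $\gamma$, the functions $[X,Y](x,\gamma(x))$ are the covariance densities of an ergodic joining of $M$ copies of $\nu$.*

*Proof.* By the first uniformity condition, the distributions $n^{-1/2}X$ have joint semiclassical defect measures along a subsequence [Z, Chapter 5]. Call these $[X,Y]$. Properties (a) and (b) are standard, as is the formula
$$\int w(\xi)X\big(fe(nq+n\xi x)\big)\overline{Y\big(f'e(nq+n\xi x)\big)}\,d\xi\to\iint w(\xi)f\bar f'\,[X,Y](x,\xi+q'(x)).$$

Pass to a subsequence along which $q\mapsto(\omega^i_n\cdot nq)_i$ generates a Young measure $(\pi_q)$. By uniformity, almost every $\pi_q$ is an $A$-invariant joining of copies of $\nu$, and second moments converge. For $X=Y$, the formula shows that the defect measure has density $[X,X]_\nu(x)$. By Cauchy–Schwarz, all the defect measures have bounded densities. The formula then identifies the covariances of $\pi_q$ as $[X,Y](x,q'(x))$.

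It remains to show that $\pi_q$ is pure, which we do by compensated compactness. Let $X$ be any tuple of coordinates, and let $f_1,f_2$ be supported in disjoint compact intervals $I_1,I_2$. The function $F_{n,i}(q)=|X(f_ie(nq))|^2$ has Fourier support in $n(C_{I_i}-C_{I_i})$. It converges weakly to $F_i(q)=\pi_q(|X(f_i)|^2)$, and $\int_{|q|\le R}F_{n,i}=O(R^4)$ for $R\ge1$.

A point of $n(C_I-C_I)$ has the form $\theta\cdot(0,1,x+y,x^2+xy+y^2)$ with $x,y\in I$. So if points from the two Fourier supports have bounded sum, both are bounded. Let $w\ge0$ be a Schwartz function with compact Fourier support, and let $\psi$ be a Schwartz function with $\hat\psi=1$ on a large ball. Then
$$\int wF_{n,1}F_{n,2}=\int w\,(F_{n,1}*\psi)(F_{n,2}*\psi)\to\int w\,(F_1*\psi)(F_2*\psi).$$
Let $\psi$ tend to a point mass and apply Fatou's lemma. Since $w$ can approximate any point mass, we get $\pi_q(|X(f_1)|^2|X(f_2)|^2)\le F_1(q)F_2(q)$ for almost every $q$. By (1), this implies (2). ∎

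**Lemma 10.** *For real $r\in L^\infty([0,1]\times\mathbb R)$, put $\mathcal R(\gamma)=\int_0^1r(x,\gamma(x))\,dx$ on the space of quadratic polynomials. The essential range of $\mathcal R$ is an interval. It contains $\iint r(x,\xi)\kappa(\xi)\,dx\,d\xi$ for every probability density $\kappa$.*

*Proof.* We use velocity averaging. Working locally in $\gamma$, we may assume $r$ has compact support. Let $\tilde r(x,k)$ be its Fourier transform in $\xi$. Plancherel in the constant and linear coefficients of $\gamma$ gives
$$\|\mathcal R(\cdot+h)-\mathcal R\|_2^2\le C\iint|\tilde r(x,k)|^2\,\frac{\min(1,k^2|h|^2)}{|k|}\,dk\,dx .$$
The right side is integrable against $|h|^{-4}dh$ on $\mathbb R^3$. Hence $\mathcal R\in H^{1/2}_{\rm loc}$.

If the range had a gap, a Lipschitz function of $\mathcal R$ would be a nonconstant indicator function in $H^{1/2}_{\rm loc}$. No such function exists [B]. Finally, the stated integral is a limit of averages of $\mathcal R$. ∎

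Fix $g\in C_c^\infty$ with $\|g\|_2=1$ and $\hat g\ne0$ on $[-2,2]$. Write $X^{(n)}(x)=X(g_{x,n})$.

## 6. Rigid sets

**Lemma 11.** *In every $A$-joining of $\nu$ with a Gaussian field $W$ of the same size as $Z$, we have $\int_0^1\operatorname{tr}[Z,W]=0$.*

*Proof.* Say that an ergodic field supported in $[0,1]$ has an *$\eta$-gap* if it has no spread of mass in $[\eta^2/8,\eta^2/2]$.

*Step 1: for every $\varepsilon>0$, the field $X_0=Z1_{[0,1]}$ can be joined at distance at most $\varepsilon$ with a field that has an $\eta$-gap for some $\eta\le\varepsilon$.*

Suppose not, and take $\eta$ small. Given $X_j$, choose a spread $\rho_j$ with mass in $[\eta^2/8,\eta^2/2]$. Let $X_{j+1}$ be the mean in Lemma 5, with $M\ge\eta^{-2}$. Realize $X_j$ as a uniformly random member of the tuple, and glue these joinings as a Markov chain. This is a reversed martingale, so $\|X_0-X_j\|^2$ is at most the total mass used. We can therefore continue until that mass lies in $[\varepsilon^2/2,\varepsilon^2]$.

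For bounded $f$, Lemma 5 gives
$$\hat X_0(f)=\hat X_j(f)\exp\Big(-\tfrac14\sum_{i<j}\rho_i(f)\Big)+O(\eta).$$
Let $\eta\to0$. Then $X_0$ has the law of an independent sum $X_\infty+W_\rho$ with $\rho\ne0$. Split $W_\rho=W_{(1-\lambda)\rho}+W_{\lambda\rho}$, resample the last term independently, and take an ergodic component. This shows that $\lambda\rho$ is a spread for every $\lambda\in(0,1)$, contradicting (4).

*Step 2: a field $X$ with an $\eta$-gap has polynomial complexity.*

Fix a uniform set for $X$. We claim there is $M$ such that, for large $n$, no $M$ of its points have the functions $X^{(n)}$ pairwise within $\eta$ and the functions $X^{(2n)}$ pairwise $\eta/2$ apart in $L^2$.

Otherwise, apply Lemma 9, Ramsey's theorem and a diagonal argument. We obtain one function $\rho(x,\xi)$ such that, for every $M$, some limit has all pair densities equal to $2\rho$. By (c), $\rho(x,\gamma(x))$ is a spread for almost every $\gamma$. By (a) and Lemma 10, the essential range of the masses is an interval containing a number at most $\eta^2/2$ and a number at least $\eta^2/8$. Spreads form a closed set, so this contradicts the gap.

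By induction, for $n=2^j$ the functions $X^{(n)}$ on the uniform set are covered by $O(M^j)$ balls of radius $\eta$ with bounded centres.

*Step 3.* For a fixed function $F$ bounded in $L^2[0,1]$, the variable $\langle F,W^{(n)}\rangle$ is Gaussian with variance $O(1/n)$. The expected maximum of $n^{O(1)}$ such variables tends to zero. By Cauchy–Schwarz, the complement of the uniform set contributes arbitrarily little. Hence in any joining,
$$\Big|\int_0^1\operatorname{tr}[X,W]\Big|=\lim_n\big|\mathbb E\langle X^{(n)},W^{(n)}\rangle_{L^2[0,1]}\big|\le\eta\|W\|.$$
Glue with the joining of Step 1 and let $\varepsilon\to0$. ∎

**Lemma 12.** *There are sets $S\subset[0,1]$ of measure arbitrarily close to one for which $Z1_S$ is isolated.*

*Proof.* Suppose no set of measure at least $1-\varepsilon$ works, and fix $\eta>0$. By (4), each such set has a spread whose support has measure in $(0,\eta]$. Start from $[0,1]$ and remove these supports successively, taking intersections at limit ordinals, until more than $\varepsilon$ has been removed. This takes countably many steps.

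Select finitely many removed sets $E_1,\dots,E_r$, in order, with total measure at least $\varepsilon/2$. The spread $\rho_j$ has trace at least $\eta_0/2$ on $E_j$. It vanishes on $E_{j+1}\cup\dots\cup E_r$.

Construct joinings $(Z,W_j)$ backwards, starting with $W_{r+1}=0$. Take $M\ge1/\eta$ copies $Z_1,\dots,Z_M$ of $Z$ realizing $\rho_j$, and glue to $(Z,W_{j+1})$ along $Z=Z_1$. Choose $i$ uniformly and independently, and take the new pair to be
$$\big(Z_i,\;W_{j+1}+(Z_i-\bar Z)1_{E_j}\big).$$
The $Z_i$ agree on the support of $W_{j+1}$. Hence
$$\int_0^1\operatorname{tr}[Z,W_1]=\Big(1-\frac1M\Big)\sum_j\int_{E_j}|\rho_j|\ge\frac{\varepsilon\eta_0}8 .$$
By Lemma 5, $\hat W_1(f)=\exp(-\frac14\sum_j\rho_j(f1_{E_j}))+O(\sqrt\eta)$ for bounded $f$. Letting $\eta\to0$ contradicts Lemma 11. ∎

Call $S\subset[0,1]$ *rigid* if $|S|\ge3/4$ and there are $\eta_1>0$ and a finite-dimensional space $\mathfrak c\subset L^\infty(S;\mathfrak l)$ such that every ergodic self-joining of $\nu$ satisfies
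$$\int_S\sigma\le\eta_1\ \Longrightarrow\ T|_S=e^\zeta,\quad\zeta\in\mathfrak c,\quad\|\zeta\|_\infty^2\le C\int_S\sigma.\tag{5}$$

**Proposition 13.** *There are rigid sets of measure arbitrarily close to one.*

*Proof.* Take $S_0$ from Lemma 12 and apply Lemma 7 to $X=Z1_{S_0}$. For $c\in\mathcal C$, put $r_c=|[cX-X]|^{1/2}$. The map $c\mapsto r_c$ is continuous into $L^2$. Pointwise, $r_{cc'}\le r_c+r_{c'}$ and $r_{c^{-1}}=r_c$.

Take a small compact identity neighbourhood $O$. Take a small open set $O'\supset O$ with at most twice its left Haar measure. For $c$ so close to the identity that $cO\subset O'$,
$$r_c\le\operatorname*{avg}_{u\in O}(r_{cu}+r_u)\le4\operatorname*{avg}_{u\in O'}r_u .$$
The right side does not depend on $c$, and it tends to zero in $L^2$ as $O'$ shrinks. By Egorov's theorem, there is $S\subset S_0$, with $S_0\setminus S$ arbitrarily small, such that $c\mapsto r_c$ is continuous into $L^\infty(S)$.

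If $\int_S\sigma$ is small, the joining lifts to one given by some $c\in\mathcal U$. By compactness of $\mathcal U$, the function $\sigma=r_c^2$ is then uniformly small on $S$. So (3) applies almost everywhere on $S$. For two such joinings,
$$\|T_c(x)Z-T_{c'}(x)Z\|=r_{c^{-1}c'}(x).$$
Thus these maps $T|_S$ are precompact in the uniform topology. By Lemma 2, their limits also come from ergodic joinings.

By gluing, the bounded $\mathcal L$-valued maps that come from ergodic self-joinings form a subgroup of the Banach–Lie group $L^\infty(S;\mathcal L)$. We have shown that this subgroup is locally compact. It has no small subgroups, so it is a finite-dimensional Lie group. Near the identity it equals $\exp\mathfrak c$, where $\mathfrak c$ is its Lie algebra. Equivalence of norms on $\mathfrak c$ gives (5). ∎

## 7. Deformations are polynomial in frequency

Fix a rigid set $S$, and define
$$V_j=\{\xi^j\zeta(x):\ x^k\zeta\in\mathfrak c\text{ for }0\le k\le2j\},\qquad V=\bigoplus_jV_j .$$
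For $\zeta\ne0$ the functions $x^k\zeta$ are linearly independent. So $V_j=0$ for $j>D$, for some $D\ge1$.

Fix a norm on $V$. For $\chi\in V$, let $|\chi(x)|$ be the largest norm of a coefficient of $\chi(x,\cdot)$. For a limit of pairs in Lemma 9, define $T(x,\xi)$ and $\sigma(x,\xi)$ as before. Put $\bar\sigma(x)=\int\sigma(x,\xi)|\hat g(\xi)|^2d\xi$.

**Lemma 14.** *If $\delta^2=\int_S\int_{-2}^2\sigma$ is sufficiently small, there is $\chi\in V$ with $\|\chi\|\asymp\delta$ such that $T=e^\chi$ on $S\times\{|\xi|\le c\|\chi\|^{-1/D}\}$. Consequently, on $S$,*
$$c\,|\chi(x)|\le\bar\sigma(x)^{1/2}\le C|\chi(x)|+C\|\chi\|^2.\tag{6}$$

*Proof.* First suppose that $\sigma\le\eta_1$ on $S\times[-r,r]$, and put $\chi=\log T$ there. By (5) and Lemma 9(c), $\chi(x,\gamma(x))\in\mathfrak c$ for almost every $\gamma$ whose graph lies in the strip. Mollify in $\xi$, and differentiate $j$ times in $\gamma$ at a constant polynomial. This gives $x^k\partial_\xi^j\chi(\cdot,\xi)\in\mathfrak c$ for $k\le2j$. Removing the mollifier, we get $\chi\in V$.

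Put $\mathcal R(\gamma)=\int_S\sigma(x,\gamma(x))\,dx$. By (5) and Fubini, almost every $z=(x,\xi)$ with $x\in S$ has this property: $\sigma(z)\le C\mathcal R(\gamma)$ for almost every $\gamma$ through $z$ with $\mathcal R(\gamma)\le\eta_1$.

If $|\xi|\le1$, average over $\gamma(y)=\xi+c_1(y-x)+c_2(y-x)^2$ with $|c_i|\le\frac12$. The value $\gamma(y)$ has density at most $1/|y-x|$. Splitting at $|y-x|=\delta$ shows that the mean of $\mathcal R$ is $O(\delta)$. Hence $\sigma=O(\delta)$ on $S\times[-1,1]$. So $T=e^\chi$ there, with $\chi\in V$ and $\|\chi\|=O(\delta)$.

Suppose the identity holds on $S\times[-r,r]$, where $1\le r\le c\|\chi\|^{-1/D}$. Then $\sigma=O(c)$ on this strip. For $r<|\xi|\le r+\varepsilon$, use curves through $z$ close to $\xi-\operatorname{sgn}(\xi)(y-x)^2$. They leave the strip on a set of length $O(\sqrt\varepsilon)$. So $\sigma(z)=O(c+\sqrt\varepsilon)\le\eta_1$, provided the constants $c$ and $\varepsilon$ are small.

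The first paragraph now extends the identity to $r+\varepsilon$, with the same polynomial. Iterate. Finally, (6) follows from the rapid decay of $\hat g$. ∎

Fix $x_0\in[0,1]$. The operator
$$\mathcal D=(x-x_0)^2\partial_\xi$$
maps $V_j$ injectively into $V_{j-1}$ for $j\ge1$. So $V$ is a direct sum of chains $v,\mathcal Dv,\dots,\mathcal D^Jv$ with $v\in V_J$.

Identify such a chain with the polynomials in $y$ of degree at most $J$, so that $\mathcal D=d/dy$. As $c\to\infty$, the space of multiples of $(y+c)^k$ converges to the space of polynomials of degree at most $J-k$. Writing $V_{\ge k}=\bigoplus_{j\ge k}V_j$, we obtain
$$e^{c\mathcal D}V_{\ge k}\longrightarrow\mathcal D^kV\qquad(c\to\infty).\tag{7}$$

## 8. An entropy inequality

Fix a uniform set $\Omega_0$ with $\nu(\Omega_0)\ge1-\varepsilon$. Let $\nu_0$ be the normalized restriction of $\nu$. A *body* is a compact symmetric convex neighbourhood of $0$ in $V$, and $B_0$ is the unit ball. Below, bodies and other parameters are fixed first. Then $s$ is taken large, and then $b$.

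**Coordinates.** For $\omega,\omega'\in\Omega_0$ and $n=e^b$, list the left sides of Lemma 9(a) over countable dense sets of test functions. The limit points of these lists as $b\to\infty$ form a compact set. Choose a nearest limit point in a Borel way. Let $\chi_b(\omega,\omega')$ be its polynomial from Lemma 14, or $\infty$ if that lemma does not apply.

The polynomial depends continuously on the limit point. So along any convergent sequence of pairs, $\chi_b$ converges to the polynomial of the limit, provided either is small. Let $\Delta_t$ act on $V_j$ by $e^{jt}$. Sequential compactness, the rule $T_{13}=T_{12}T_{23}$ and Lemma 9(b) give
$$\begin{aligned}\chi_b(\omega,\omega'')&\approx\chi_b(\omega,\omega')+\chi_b(\omega',\omega''),\\ \chi_{b+t}(\omega,\omega')&\approx\Delta_t\chi_b(\omega,\omega'),\\ \chi_b(\omega Q,\omega'Q)&\approx e^{c\mathcal D}\chi_b(\omega,\omega')\qquad\text{if }Q'=ce^b(x-x_0)^2 .\end{aligned}\tag{8}$$
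Each relation holds with error $O(e^{-2s})$, whenever the points lie in $\Omega_0$ and all but one of its terms are $O(e^{-s})$.

**Partitions.** For a body $B$, choose a maximal set of centres whose mutual coordinates $\chi_b$ lie outside $e^{-s}B$. It is finite because $\Omega_0$ is compact. Assign each point to a centre within $e^{-s}B$. This gives a partition $\mathcal P_{b,s}(B)$. By (8) and volume packing:

- **(P1)** Two points in one cell have $\chi_b\in3e^{-s}B$.
- **(P2)** A set whose pairs all have $\chi_b\in e^{-s}B'$ meets at most $C\operatorname{vol}(B+B')/\operatorname{vol}B$ cells. Here $C$ depends only on $\dim V$.

By induction on $b$, the number of cells is $O(e^{C_Sb})$, where $C_S$ depends only on $V$. Let $H_{b,s}(B)$ be the entropy of the partition under $\nu_0$.

For $t\in\mathbb N$, put
$$B_t=\sum_{k=0}^De^{2kt}\,(B_0\cap\mathcal D^kV).$$
Elements of $\mathcal D^kV$ are divisible by $(x-x_0)^{2k}$, with bounded quotient. So, uniformly in $t$,
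$$|\chi(x)|\le C\qquad\text{for }\chi\in B_t,\ x\in S,\ |x-x_0|\le e^{4-t}.\tag{9}$$

**Proposition 15.** *There is $C$, depending only on $\dim V$ and $D$, such that*
$$\liminf_{\varepsilon\to0}\,\liminf_{R\to\infty}\,\liminf_{N\to\infty}\ \operatorname*{avg}_{R<s\le2R}\frac1N\Big(\sum_{b\le N}\big[H_{b,s}(B_0)-H_{b,s}(B_t)\big]-2t\,H_{N,s}(B_0)\Big)\ge-C .$$
*Here $s$ and $b$ are integers, and the boundedly many small values of $b$ are omitted.*

*Proof.* It suffices to prove the bound for every choice of iterated ultralimits. Let $\mathcal H(B)$ be the limit of the average of $H_{b,s}(B)-H_{b,s}(B_0)$ over $s$ and $b$. Let $\beta$ be the limit of the average of $H_{N,s}(B_0)/N$. Put $\tau=2t$. All $O(1)$ terms below are uniform in $\tau$ and in the bodies.

- **(H1)** If $B'\subset2B$, then $\mathcal H(B)\le\mathcal H(B')+O(1)$.
- **(H2)** If $B',B''\subset B$, then $\mathcal H(B'\cap B'')+\mathcal H(B)\le\mathcal H(B')+\mathcal H(B'')+O(1)$.
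- **(H3)** If $u$ is the scalar $e^\tau$ or a shear $e^{c\mathcal D}$, then $\mathcal H(uB)-\mathcal H(uB')=\mathcal H(B)-\mathcal H(B')+O(1)$.
- **(H4)** $\mathcal H(B)-\mathcal H(\Delta_\tau B)=\beta\tau+O(1)$.

Properties (H1) and (H2) follow from (P1), (P2) and submodularity of entropy. Property (H4) follows from (8) by telescoping in $b$. The scalar case of (H3) follows by shifting $s$.

For a shear, use the element $Q$ in (8). It preserves $\nu$, and it maps a subset of $\Omega_0$ of measure at least $1-2\varepsilon$ into $\Omega_0$. Write the entropy difference as a difference of two conditional entropies. Both have bounded branching, by (P2). Restricting to that subset, or to its image, changes them by $O(1)+O_{B,B'}(\varepsilon)$. This proves (H3).

For a subspace $F\subset V$, define
$$B^F=B+e^\tau(B\cap F),\qquad \mathfrak g_F(B)=\mathcal H(B)-\mathcal H(B^F),\qquad \mathfrak d(F)=\inf_B\mathfrak g_F(B).$$

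*Step 1: monotonicity.* We claim that
$$B'\subset B\ \text{ and }\ B\cap F\subset2B'\quad\Longrightarrow\quad \mathfrak g_F(B')\le \mathfrak g_F(B)+O(1).\tag{10}$$
Indeed, $B$ and $B'^F$ both lie in $B^F$, and $B\cap B'^F\subset5B'$. Apply (H2) and (H1).

*Step 2: thin bodies attain the infimum.* Let $E$ be a body in $F$. By (10), $\mathfrak g_F(E+\lambda B_0)$ stays within $O(1)$ of some number $\mathfrak d_E$ as $\lambda\to0$.

For another body $E'$ in $F$, the function $\phi(\lambda)=\mathcal H(E+\lambda B_0)-\mathcal H(E'+\lambda B_0)$ is bounded. For small $\lambda$, (H3) gives
$$\mathfrak d_E-\mathfrak d_{E'}=\phi(\lambda)-\phi(e^{-\tau}\lambda)+O(1).$$
Telescoping shows that $\mathfrak d_E=\mathfrak d_{E'}+O(1)$. Given any body $B$, take $E'=\frac12(B\cap F)$. Then (10) gives $\mathfrak d_{E'}\le \mathfrak g_F(B)+O(1)$. Therefore $\mathfrak d_E=\mathfrak d(F)+O(1)$ for every $E$.

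*Step 3: growth in frequency.* Choose $\lambda_D\gg\lambda_{D-1}\gg\dots\gg\lambda_0$ successively, and put
$$B^{(k)}=\sum_je^{\tau\min(j,k)}\lambda_j\,(B_0\cap V_j).$$
Up to a factor 2, $B^{(k)}$ equals $(B^{(k-1)})^{V_{\ge k}}$. By Step 2 and (10), this step lowers $\mathcal H$ by at most $\mathfrak d(V_{\ge k})+O(1)$. Since $B^{(D)}=\Delta_\tau B^{(0)}$, (H4) gives
$$\beta\tau\le\sum_{k\ge1}\mathfrak d(V_{\ge k})+O(1).$$

*Step 4: degeneration.* By (H3), $\mathfrak d(e^{c\mathcal D}V_{\ge k})=\mathfrak d(V_{\ge k})+O(1)$. For fixed $B$, the body $B^F$ depends continuously on $F$. Hence (7) gives
$$\mathfrak d(\mathcal D^kV)\ge \mathfrak d(V_{\ge k})-O(1).$$

*Step 5.* Start with $B_0$ and apply $B\mapsto B^{\mathcal D^kV}$ for $k=1,\dots,D$. The result lies in $2^DB_t$. Thus
$$\mathcal H(B_0)-\mathcal H(B_t)\ge\sum_{k\ge1}\mathfrak d(\mathcal D^kV)-O(1)\ge2\beta t-O(1).\qquad∎$$

*Remark.* The factor 2 is the essential use of cubic invariance. With quadratic phases one has only $\mathcal D=(x-x_0)\partial_\xi$, and the factor is 1. In the theta model, $V$ consists of the polynomials of degree at most 2 in $(x,\xi)$, and both rates equal 4.

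## 9. Proof of Theorem 3

Write $\iota_{b,s}(B)(\omega)=-\log\nu_0(\text{cell of }\omega)$, so that its mean is $H_{b,s}(B)$.

We use the following observation for several pseudometrics on $\Omega$. Suppose each ball of radius $2\theta$ centred in $\Omega_0$ meets at most $C$ cells. Then each point of $\Omega$ is within $\theta$ of at most $C$ cells. Summing over cells gives
$$\int e^{\iota(\omega)}\,\nu\big(\operatorname{Ball}(\omega,\theta)\big)\,d\nu_0(\omega)\le C.\tag{11}$$

**Lemma 16.** *We have $\iota_{b,s}(B)\ge b-O(1)$. There is also a constant $\Lambda$, depending only on $\mu$ and $Z$, such that $\nu_0(\iota_{b,s}(B)>\Lambda b)\to0$ as $b\to\infty$, for almost every $\nu$ and every rigid set.*

*Proof.* Put $n=e^b$. Since $|S|\ge3/4$, points in one cell satisfy
$$\operatorname{Re}\langle Z^{(n)}_{\omega'},Z^{(n)}_\omega\rangle_{L^2[0,1]}\ge\|Z\|^2/4 .$$
For fixed $\omega\in\Omega_0$, the inner product equals $Z(f)(\omega')$ for some $f$ with $\|f\|_2^2=O(1/n)$. By Chebyshev's inequality, each cell has measure $O(1/n)$.

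For an interval $J$, consider the normalized $L^2(J)$ distance between the functions $Z^{(n)}$. Let $h_\theta(\nu,J)$ be the infimum of those $\lambda$ for which, with probability tending to one, the $\theta$-ball about $\omega$ has measure at least $n^{-\lambda}$. This quantity is covariant under affine maps.

Let $x$ be a density point of a rigid set $S$, and let $J$ be a short interval centred at $x$. For large $s$, (6) shows that the cells have diameter at most $\theta$. So $h_\theta(\nu,J)\le C_S$. Dilations act ergodically. Applying this at one typical pair $(\nu,x)$ therefore shows that
$$h:=\sup_\theta\operatorname*{ess\,sup}_\nu h_\theta(\nu,[0,1])<\infty .$$
By Lemma 14 and (P2), small balls for $J=[0,1]$ meet boundedly many cells. So (11) gives the claim with $\Lambda=h+1$. ∎

**A scale-covariant measure of information.** Given parameters $s,\ell,\delta>0$, put $w=|Z_\omega^{(e^b)}-Z_{\omega'}^{(e^b)}|^2$. For integers $a,b$, define the pseudometric
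$$d_{x,a,b}(\omega,\omega')=\operatorname*{avg}_{|y-x|\le e^a}\min\Big\{1,\ e^s\Big(\operatorname*{avg}_{|z-y|\le\ell e^a}w(z)\Big)^{1/2}\Big\}.$$
Let $\nu_\omega$ be the $A$-ergodic component of $\omega$, and put
$$u_x(a,b)(\omega)=-\log\nu_\omega\Big\{\omega':\ \sup_{a'\le a}d_{x,a',b}(\omega,\omega')\le\delta\Big\}.$$
This is nondecreasing in $a$. By dilation invariance, its law under $\mu$ depends only on $a+b$.

Set $\bar u=\min(u,\Lambda N)$ and
$$\Xi=\frac1{tN}\Big(\sum_{b=1}^N\big[\bar u_x(0,b)-\bar u_x(-t,b)\big]-\sum_{b=N+1}^{N+t}\bar u_x(-t,b)\Big).$$
The variables $\bar u_x(0,b)$ and $\bar u_x(-t,b+t)$ have the same law, so the expectation telescopes. Hence
$$\Xi\ge-\Lambda,\qquad\mathbb E_\mu\,\Xi\le0.\tag{12}$$

Let $\Xi(\nu,x_0)$ be the average of $\Xi$ over $\omega\sim\nu$, over $|x-x_0|\le e^{-t}$, and over integers $R<s\le2R$. We will show that, for almost every $\nu$ and every density point $x_0$ of a rigid set,
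$$\liminf_{\delta\to0}\,\liminf_{t\to\infty}\,\liminf_{R\to\infty}\,\liminf_{\ell\to0}\,\liminf_{N\to\infty}\ \Xi(\nu,x_0)\ge1,\tag{13}$$
with $\delta$ and $\ell$ taken along fixed sequences. By Proposition 13, this covers almost every pair $(\nu,x_0)$ with $x_0\in[0,1]$. Fatou's lemma then contradicts (12), and Theorem 3 follows.

**Proof of (13).** Fix $\nu$, $S$ and $x_0$; constants may depend on these. Take $\delta$ small, then $\kappa\ll\delta$, then $t$ large, and then $\varepsilon\le\kappa$ small. The remaining parameters follow in the order of (13). Write
$$\iota=\iota_{b,s}(B_0),\qquad\iota'=\iota_{b,s}(\kappa B_t).$$

*The wide box.* Consider a limit of pairs in $\Omega_0$ with $d_{x,0,b}\le2\delta$. By concavity,
$$\int_0^1\min\{1,e^s\bar\sigma^{1/2}\}=O(\delta).$$
Since $\bar\sigma$ is bounded, Lemma 14 applies. By (6), $\int_S\min\{1,e^s|\chi(y)|\}\,dy=O(\delta)$. The space $V$ is finite-dimensional, so this forces $\|\chi\|\le e^{-s}$ when $\delta$ is small. Now (P2) and (11) give
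$$\mathbb E_{\nu_0}\big(\iota-u_x(0,b)\big)_+=O(1).\tag{14}$$

*The narrow box.* Consider a limit of pairs lying in one cell of $\mathcal P_{b,s}(\kappa B_t)$. By (6) and (9), $e^s\bar\sigma^{1/2}=O(\kappa)$ at points of $S$ within $e^{4-t}$ of $x_0$. There $S$ has density at least $1-\kappa$, and $\bar\sigma$ is bounded off $S$. Apply Lebesgue differentiation to $1_S$. For small $\ell$ and large $b$, we find that every cell has $d_{x_0,3-t,b}$-diameter $O(\kappa)$.

For a pair in one cell, let $w^*$ be the maximal function of $w$ over radii at most $\ell e^{-t}$. On intervals $I$ of that length, Kolmogorov's inequality gives $\operatorname{avg}_I\sqrt{w^*}\le C(\operatorname{avg}_{3I}w)^{1/2}$. Hence $\min\{1,e^s\sqrt{w^*}\}$ has mean $O(\kappa)$ on $|y-x_0|\le2e^{-t}$.

By the Hardy–Littlewood inequality, $\sup_{a\le-t}d_{x,a,b}\le\delta$ outside a proportion $O(\kappa/\delta)$ of the centres $x$. Apply Fubini's theorem and Markov's inequality. Outside a set of $(x,\omega)$ of probability $O(\kappa/\delta)$, half of the cell of $\omega$ lies in the ball defining $u_x(-t,b)$. There,
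$$u_x(-t,b)\le\iota'+O(1).\tag{15}$$

*Conclusion.* Add to this exceptional set the complement of $\Omega_0$ and the event $\iota>\Lambda b$. By Lemma 16, its probability is still $O(\kappa/\delta)$.

By (P2), $\mathbb E\,e^{\iota-\iota'}\le e^{Ct}$. So the exceptional set contributes at most $O(t\kappa/\delta)+O(1)$ to $\mathbb E(\iota-\iota')$. On that set we use the bound $\bar u_x(0,b)\ge\bar u_x(-t,b)$. Also, (P2) gives $H_{b,s}(\kappa B_t)\le H_{b,s}(B_t)+O(\log\frac1\kappa)$. For large $b\le N$, (14) and (15) therefore give
$$\mathbb E\big[\bar u_x(0,b)-\bar u_x(-t,b)\big]\ge H_{b,s}(B_0)-H_{b,s}(B_t)-O\Big(\log\frac1\kappa+\frac{t\kappa}\delta\Big).$$
For $N<b\le N+t$, (15) gives
$$\mathbb E\,\bar u_x(-t,b)\le H_{N,s}(B_0)+O(N\kappa/\delta)+o(N).$$

Now apply Proposition 15. In the limit, $\Xi(\nu,x_0)$ is at least
$$(2-1)\operatorname*{avg}_s\frac{H_{N,s}(B_0)}N-O\Big(\frac{\log(1/\kappa)}t+\frac\kappa\delta\Big).$$
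By Lemma 16, $H_{N,s}(B_0)/N\ge1-o(1)$. Let $t\to\infty$ and then $\kappa\to0$. This proves (13), and with it Theorems 3, 1 and 2. ∎

## References

- [B] H. Brezis, *How to recognize constant functions. Connections with Sobolev spaces*, Russian Math. Surveys 57 (2002).
- [BDG] J. Bourgain, C. Demeter, L. Guth, *Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three*, Ann. of Math. 184 (2016).
- [CM] F. Cellarosi, J. Marklof, *Quadratic Weyl sums, automorphic functions, and invariance principles*, arXiv:1501.07661.
- [CKMS] C. Chen, B. Kerr, J. Maynard, I. Shparlinski, *Metric theory of Weyl sums*, arXiv:2011.09306.
- [FF] L. Flaminio, G. Forni, *Equidistribution of nilflows and bounds on Weyl sums*, arXiv:2302.03618.
- [GM] J. Griffin, J. Marklof, *Limit theorems for skew translations*, arXiv:1407.4320.
- [HS] M. Hochman, P. Shmerkin, *Local entropy averages and projections of fractal measures*, Ann. of Math. 175 (2012).
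- [JH] W. Jurkat, J. van Horne, *The proof of the central limit theorem for theta sums*, Duke Math. J. 48 (1981).
- [LY] F. Ledrappier, L.-S. Young, *The metric entropy of diffeomorphisms*, I and II, Ann. of Math. 122 (1985).
- [M] J. Marklof, *Limit theorems for theta sums*, Duke Math. J. 97 (1999).
- [MT] G. Margulis, G. Tomanov, *Invariant measures for actions of unipotent groups over local fields on homogeneous spaces*, Invent. Math. 116 (1994).
- [T] T. Tao, *Hilbert's Fifth Problem and Related Topics*, AMS, 2014.
- [VW] R. Vaughan, T. Wooley, *A special case of Vinogradov's mean value theorem*, Acta Arith. 79 (1997).
- [W] T. Wooley, *The cubic case of the main conjecture in Vinogradov's mean value theorem*, Adv. Math. 294 (2016).
- [Z] M. Zworski, *Semiclassical Analysis*, AMS, 2012.
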